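\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{qun*}{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\lfi}{\mathfrak{k}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\mfL}{\mathfrak{L}}
\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcX}{\mathcal{X}}
\DeclareMathOperator{\Ad}{Ad}
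\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Sharp bounds for representation growth]{Sharp bounds for the
representation growth of compact $p$-adic analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the representation zeta function of a compact $p$-adic
analytic group with semisimple Lie algebra has abscissa of convergence
at most $1$. Equality holds precisely if there is a simple factor of
type $A_1$; otherwise the abscissa is at most $7/8$.

For a compact discrete valuation ring $\lri$ of characteristic $0$, we
show that the abscissa of $\SL_n(\lri)$ equals $2/n$ if and only if
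$n\le 7$, and that it lies between $1/4$ and $1/2$ for all $n\ge 4$. We
also sharpen the upper bound of Avni, Klopsch, Onn and Voll for groups
with an arbitrary perfect Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact $p$-adic analytic group whose Lie algebra is
perfect. For each $n\in\N$ the group has a finite number $r_n(G)$ of
continuous irreducible complex representations of dimension $n$, up to
isomorphism. These numbers are the coefficients of the
\emph{representation zeta function}
$$
\zeta_G(s)=\sum_{n=1}^\infty r_n(G)\,n^{-s}.
$$
Its \emph{abscissa of convergence} $\alpha(G)$ measures the polynomial
growth rate of $r_1(G)+\dots+r_n(G)$. It is unchanged on passing to an
open subgroup; see \cite[Corollary~4.5]{LaLu08}.

Let $\lri$ be a compact discrete valuation ring of characteristic $0$,
with maximal ideal $\mfp$ and field of fractions $\lfi$. Let $\mfg$ be
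an $\lri$-Lie lattice such that $\mfL:=\lfi\otimes_\lri\mfg$ is perfect
of dimension $d\geq 1$. Call $m\in\N$ \emph{permissible} if $\mfp^m\mfg$
is potent and saturable, as it is for all large $m$, and in this case
put $\mathsf{G}^m:=\exp(\mfp^m\mfg)$. Write $2\sigma$ and $2\rho$ for
the least and the largest rank of the form $y([\cdot,\cdot])$, where $y$
runs through the non-zero linear functionals on $\mfL$. Avni, Klopsch,
Onn and Voll proved in \cite[Theorem~1.1]{AKOV12} that
\begin{equation}\label{equ:AKOV}
(d-2\rho)\rho^{-1}\le\alpha(\mathsf{G}^m)\le(d-2\sigma)\sigma^{-1}.
\end{equation}
Our first result replaces the dimension of a stabiliser, which governs
this upper bound, by the dimension of an abelianisation.

\begin{thm}\label{thm:general}
Let $\mfg$ be as above, and let $m$ be permissible. Then
$$
\alpha(\mathsf{G}^m)\le\max_{\mfh}\
\frac{2\dim(\mfh/[\mfh,\mfh])}{\codim\mfh},
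$$
where $\mfh$ runs through the subalgebras of
$\overline{\lfi}\otimes_\lfi\mfL$ whose codimension is even and at least
$2\sigma$.
\end{thm}

As $\dim\mfh\le d-2\sigma$, this implies the upper bound in
\eqref{equ:AKOV}. Our principal results concern semisimple Lie algebras.
We say that $G$ is \emph{of type $\Phi$} if its $\Q_p$-Lie algebra is
simple and has absolute root system $\Phi$ when regarded as a Lie
algebra over its centroid. No assumption is made on $p$, on
ramification or on the form of the Lie algebra.

\begin{thm}\label{thm:simple}
Let $G$ be a compact $p$-adic analytic group of type $\Phi$, and let $h$
be the Coxeter number of $\Phi$.
\begin{enumerate}
\item[(a)] One has
$$
\frac2h\le\alpha(G)\le\max\Big\{\frac2h,\ \frac{h-2}{h+2}\Big\}.
$$
In particular, $\alpha(G)=2/h$ for the types $A_1$, $A_2$, $A_3$ and
$B_2$.
\item[(b)] If $\Phi$ is $B_r$, $C_r$ or $D_r$, then
$\alpha(G)\le(3h+16)/(4h+8)$.
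\end{enumerate}
\end{thm}

\begin{thm}\label{thm:typeA}
Let $G$ be a compact $p$-adic analytic group of type $A_{n-1}$. Then
$\alpha(G)=2/n$ for $2\le n\le7$, and $\alpha(G)\le1/2$ for all $n\ge4$.
Moreover, for all $n\ge 2$ and all $\lri$,
$$
\alpha(\SL_n(\lri))\ge\frac{\lfloor n^2/4\rfloor}{n^2-1}\ge\frac14.
$$
Consequently, $\alpha(\SL_n(\lri))=2/n$ if and only if $n\le7$.
\end{thm}

\begin{cor}\label{cor:uniform}
Let $G$ be a compact $p$-adic analytic group with semisimple Lie
algebra. If the Lie algebra has a simple factor of type $A_1$, then
$\alpha(G)=1$. Otherwise $\alpha(G)\le7/8$.
\end{cor}

Thus $1$ is the optimal uniform bound for semisimple groups, and $1/2$
is the optimal uniform bound for the groups $\SL_n(\lri)$ with $n\ge4$.

\smallskip

We compare these statements with earlier work. For $\SL_n(\lri)$ the
upper bound in \eqref{equ:AKOV} is $n-1$. The first bounds independent
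of the rank are due to Aizenbud and Avni \cite{AiAv16}, who linked the
problem to rational singularities of representation varieties of surface
groups. They obtained $745$ in general and $22$ in type~$A$. Budur
\cite{Bu21} proved $\alpha(\SL_n(\lri))<2$. Following improvements by
Kapon \cite{Ka19} and by Glazer and Hendel \cite{GlHe20}, Herbig,
Schwarz and Seaton \cite{HSS24} established $\alpha(G)<2$ for all
semisimple groups. To our knowledge this is the best uniform bound in
the literature. It cannot be lowered by the same criterion, which only
compares $\alpha(G)$ with even integers.

The lower bound $2/h$ in Theorem~\ref{thm:simple} is due to Larsen and
Lubotzky \cite{LaLu08}. They showed that it is attained by norm one
groups of division algebras, and that $\alpha(G)\ge1/15$ for isotropic
groups. The values $1$, $2/3$ and $1/2$ for $\SL_2$, $\SL_3$ and $\SL_4$
can be read off from explicit formulae in \cite{Ja06}, \cite{AKOV13}
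and, for odd $p$, \cite{Zo17}. The values for $B_2$ and for $\SL_5$,
$\SL_6$ and $\SL_7$ appear to be new. For groups that are not semisimple
there is no uniform bound; see \cite{PePi26}.

The closest precursor of Theorem~\ref{thm:general} is a theorem of
Zordan \cite[Theorem~A]{Zo17}. Assuming that the rank loci of $\mfg$ are
geometrically smooth, it expresses the abscissa by the same quotient,
taken over stabilisers modulo $\mfp$. Our inequality needs no smoothness
hypothesis. The subalgebras in its proof are analogues of the shadows of
\cite{AKOV16}, and we control them by differentiating a rank condition,
as in the argument of Duflo and Vergne \cite{DuVe69}.

The proofs of the upper bounds begin with a resolution of singularities,
which reduces convergence to inequalities between indices of lattices
over a valued field. In the simple case we then diagonalise a generic
element of the Lie algebra, and study the position of the standard
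lattice relative to the resulting torus. Two of the estimates used here
are modelled on the dimension formula for affine Springer fibres
\cite{KaLu88} and on the study of semi-infinite orbits in \cite{MiVi07};
we prove what we need directly. We do not determine
$\alpha(\SL_n(\lri))$ for $n\ge8$, and we do not claim that the constant
$7/8$ is optimal.

\smallskip

\noindent\textit{Organisation.} Section~\ref{sec:valuations} contains
the convergence criterion and the proof of Theorem~\ref{thm:general}.
Theorem~\ref{thm:simple}(a) is proved in Section~\ref{sec:simple}, and
Theorem~\ref{thm:typeA} in Section~\ref{sec:typeA}. In
Section~\ref{sec:classical} we deduce Theorem~\ref{thm:simple}(b) and
Corollary~\ref{cor:uniform}.

\smallskip

\noindent\textit{Notation.} We write $q=|\lri/\mfp|$ and fix a
uniformiser $\pi$ of $\lri$. Let $F$ be a field with a normalised
discrete valuation $v$, and let $L,L'$ be full lattices in the same
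$F$-vector space. We put $[L:L']:=v(\det f)$, where $f$ is any linear
map with $f(L)=L'$. This index is additive, and it equals the length of
$L/L'$ if $L'\subseteq L$.

\section{Zeta functions and valuations}\label{sec:valuations}

\subsection{The integral formula}
Fix a basis of $\mfg$. For a functional $y$, identified with its $d$
coordinates, let $\mcR(y)$ be the matrix of the form
$y([\cdot,\cdot])$. Let $\Pf_j(y)$ be the set of Pfaffians of its
principal $2j\times2j$ submatrices, where $0\le j\le J:=\lfloor
d/2\rfloor$ and $\Pf_0(y)=\{1\}$. We write $\lVert\cdot\rVert$ for the
largest $\mfp$-adic absolute value attained on a set. For $y\in\lri^d$
and $N\in\N$, the image of $\mcR(y)$ modulo $\mfp^N$ has cardinality
$\deg(y,N)^2$, where
$$
\deg(y,N):=\max_j\,q^{jN}\lVert\Pf_j(y)\rVert .
$$
Put $W(\lri):=\lri^d\setminus\mfp\lri^d$, and give $\lri^d$ Haar measure
$1$. The Kirillov orbit method yields
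\begin{equation}\label{equ:zeta}
\zeta_{\mathsf{G}^m}(s)=q^{dm}\Big(1+\sum_{N\ge1}q^{dN}
\int_{W(\lri)}\deg(y,N)^{-s-2}\,dy\Big);
\end{equation}
see \cite[Section~2.1]{AKOV12}. Let $\mcP$ be the ideal of $\lfi[x,y]$
generated by the sets $x^{J-j}\Pf_j(y)$, and let $\lVert\mcP\rVert$
refer to these generators. By \eqref{equ:zeta}, the zeta function
converges at a real number $s$ if and only if
\begin{equation}\label{equ:integral}
\int_{\mfp\times W(\lri)}|x|^{-d-1}
\big(|x|^{-J}\lVert\mcP(x,y)\rVert\big)^{-s-2}\,dx\,dy<\infty.
\end{equation}

\subsection{Test points}\label{sec:test}
A \emph{test field} is an extension $F$ of $\lfi$ which is complete for
a normalised discrete valuation $v$ that is \emph{trivial} on $\lfi$. We
denote its valuation ring by $O$ and a uniformiser by $\varpi$. Its
residue field has characteristic $0$. Let $\mcD(F)$ be the $O$-module of
$\lfi$-linear derivations $\partial$ of $F$ such that
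$$
v(\partial f)\ge v(f)\qquad\text{for all }f\in F.
$$
Equivalently, $\partial O\subseteq O$ and $\partial\varpi\in\varpi O$.
If $F'$ is a finite extension of $F$, then the unique extension of
$\partial\in\mcD(F)$ to $F'$ belongs to $\mcD(F')$. Indeed, $F'$ arises
from $F$ by an unramified extension followed by the extraction of a root
of a uniformiser, and both steps preserve the two conditions.

Put $\mfL_O:=O\otimes_\lfi\mfL$ and $\mfL_O^\vee:=\Hom_O(\mfL_O,O)$.
Derivations act on these modules coordinatewise. A \emph{test point} is
a triple $(F,y,N)$, with $F$ a test field, $y\in\mfL_O^\vee$ and
$N\in\N$, such that
\begin{enumerate}
\item[(T1)] the coordinates of $y$ are algebraically independent over
$\lfi$;
\item[(T2)] the reduction of $\mcR(y)$ modulo $\varpi$ has rank at least
$2\sigma$;
\item[(T3)] the submodule $T(y):=\{\partial y\mid\partial\in\mcD(F)\}$
of $\mfL_O^\vee$ contains $\varpi^N\mfL_O^\vee$.
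\end{enumerate}
Let $e_1,\dots,e_d\in\N_0\cup\{\infty\}$ be the valuations of the
elementary divisors of $\mcR(y)$. We attach to the test point the two
numbers
$$
H:=[T(y):\varpi^N\mfL_O^\vee]\qquad\text{and}\qquad
\eta:=\frac12\sum_{i=1}^d\max\{0,N-e_i\}.
$$
Informally, the test point describes a family of about $q^H$ functionals
of level $N$, which give rise to characters of degree $q^\eta$.

\begin{pro}\label{pro:criterion}
Let $a\ge0$, and suppose that $H\le(a+2)\eta$ for every test point. Then
$\alpha(\mathsf{G}^m)\le a$.
\end{pro}

\begin{proof}
Let $s>a$. Take a log resolution $Y\to\mathbb{A}^{d+1}$ of the ideal
$x\mcP$, defined over $\lfi$. For a prime divisor $E$ on $Y$ put
$$
N:=\ord_E(x),\qquad A:=1+\ord_E(\text{Jacobian}),\qquad
\eta_E:=JN-\ord_E(\mcP).
$$
The preimage of $\mfp\times W(\lri)$ in $Y(\lfi)$ is compact. Near each
of its points the integrand of \eqref{equ:integral}, multiplied by the
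Jacobian, is a monomial in the absolute values of local coordinates;
cf.\ \cite{Ig00}. The integral therefore converges provided that
\begin{equation}\label{equ:positive}
A-(d+1)N+(s+2)\eta_E>0
\end{equation}
for each component $E$ of the normal crossings divisor that meets this
preimage. If $N=0$, then $\eta_E=0$ and \eqref{equ:positive} is clear.

Suppose that $N>0$. Then $E$ contains a point above $(0,y_0)$ for some
$y_0\in W(\lri)$. Hence $\mcR(y)$ has rank at least $2\sigma$ at the
generic point of $E$, and $\eta_E\ge\sigma N>0$. Choose local
coordinates $z_0,\dots,z_d$ at this generic point, with $z_0$ an
equation for $E$. The derivations
$$
\partial_0:=z_0\,\partial/\partial z_0,\qquad
\partial_i:=\partial/\partial z_i\quad(1\le i\le d)
$$
of $K:=\lfi(x,y)$ do not decrease $\ord_E$. The square matrix with rows
$(\partial_ix,\partial_iy)$ has determinant of order $A$, and the
entries of its first column have order at least $N$. Expanding along
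this column, we see that the vectors $\partial_iy$ span a lattice of
index at most $A-N$ in the standard lattice.

Now adjoin indeterminates $u_1,\dots,u_d$ to $K$. Extend $\ord_E$ by the
Gauss valuation, which assigns to a polynomial in $u$ the least order of
a coefficient, and let $F$ be the completion. The derivations
$\partial/\partial u_j$ belong to $\mcD(F)$, and so do the $\partial_i$,
extended by $\partial_iu_j=0$. Put $y':=y+xu$. Then $T(y')$ contains
$x\mfL_O^\vee=\varpi^N\mfL_O^\vee$, and
$\partial_iy'\equiv\partial_iy$ modulo $\varpi^N$. Thus $(F,y',N)$ is a
test point with $H\ge dN-(A-N)$. As $y'\equiv y$ modulo $\varpi^N$, it
has $\eta=\eta_E$. The left-hand side of \eqref{equ:positive} is
therefore at least $-H+(s+2)\eta\ge(s-a)\eta>0$.
\end{proof}

\subsection{A general bound for the abscissa of convergence}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\beta$ be the maximum in the theorem, and let $(F,y,N)$ be a test
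point. For $1\le k\le N$ put
$$
\mfL^{(k)}:=\{X\in\mfL_O\mid y([X,\mfL_O])\subseteq\varpi^kO\}.
$$
By the Jacobi identity this is a Lie subring, so its reduction $\mfh_k$
modulo $\varpi$ is a subalgebra. The codimension of $\mfh_k$ is the
number of indices $i$ with $e_i<k$. It is even, it is at least $2\sigma$
by (T2), and
$$
\sum_{k=1}^N\codim\mfh_k=2\eta.
$$
Subalgebras of given dimension, with derived algebra of given dimension,
form a locally closed $\lfi$-subvariety of a Grassmannian. If this has a
point over the residue field of $F$, it has one over $\overline\lfi$.
Hence $2\dim(\mfh_k/[\mfh_k,\mfh_k])\le\beta\codim\mfh_k$.

Let $X,X'\in\mfL^{(k)}$ and $\partial\in\mcD(F)$. Applying $\partial$ to
$y([X,X'])\in\varpi^kO$ gives
$$
(\partial y)([X,X'])+y([\partial X,X'])+y([X,\partial X'])\in\varpi^kO.
$$
The second and third terms lie in $\varpi^kO$, and hence so does the
first. Consequently, if $z\in T(y)\cap\varpi^{k-1}\mfL_O^\vee$, then the
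reduction of $\varpi^{1-k}z$ vanishes on $[\mfh_k,\mfh_k]$. Filtering
$T(y)$ by its intersections with the lattices $\varpi^k\mfL_O^\vee$, we
obtain
$$
H\le\sum_{k=1}^N\big(\codim\mfh_k+\dim(\mfh_k/[\mfh_k,\mfh_k])\big)
\le(2+\beta)\eta.
$$
Now apply Proposition~\ref{pro:criterion}.
\end{proof}

\section{Bounds for simple groups}\label{sec:simple}

From now on $\mfL$ is absolutely simple, with root system $\Phi$ of rank
$r$ and Coxeter number $h$. The number of positive roots is
$\kappa=rh/2$. Every group of type $\Phi$ is commensurable with a group
$\mathsf{G}^m$ arising from such a Lie algebra.

\subsection{Lattices and a maximal torus}
Let $F$ be a test field containing a finite extension $\lfi'$ of $\lfi$
that splits $\mfL$. The valuation is trivial on $\lfi'$, and the
elements of $\mcD(F)$ vanish on it. Let $\mathbf{G}$ be the split
adjoint group of $\mfL$ over $\lfi'$, and $\mathbf{T}$ a split maximal
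torus. We write $\mft$ and $\mft_O$ for the $F$-points and the
$O$-points of the Lie algebra of $\mathbf{T}$, and similarly for other
subgroups. Since the residue characteristic is $0$, the lattices
$\mfL_O$ and $\mft_O$ are self-dual for the Killing form.

For a function $w\colon\Phi\to\N_0$ with $w_{-\alpha}=w_\alpha$, put
$$
\Lambda_w:=\{z\in\mft\mid v(\alpha(z))\ge w_\alpha
\text{ for all }\alpha\in\Phi\}\subseteq\mft_O.
$$
The following lemma is a version of a root count which is familiar from
Witten zeta functions; cf.\ \cite[Section~5]{LaLu08}.

\begin{lem}\label{lem:roots}
The average of $w$ over any Weyl group orbit in $\Phi$ is at most
$[\mft_O:\Lambda_w]/r$. In particular,
$\sum_{\alpha>0}w_\alpha\le\frac h2[\mft_O:\Lambda_w]$.
\end{lem}

\begin{proof}
For $k\ge0$ let $V_k$ be the real span of the roots with $w_\alpha\ge
k$. Choose a basis of $V_0$ which contains, for each $k$, a basis of
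$V_k$ consisting of such roots. It is also a basis of the dual of
$\mft_O$, and its members suffice to define $\Lambda_w$. Hence
$[\mft_O:\Lambda_w]=\sum_{k\ge1}\dim V_k$.

Let $\Omega$ be an orbit. The sum of the orthogonal projections onto the
lines $\mathbb{R}\alpha$, $\alpha\in\Omega$, commutes with the Weyl
group, so it is the scalar $|\Omega|/r$. Multiplying by the projection
onto $V_k$ and taking traces gives $|\Omega\cap V_k|\le|\Omega|\dim
V_k/r$. It remains to sum over $k\geq 1$.
\end{proof}

Let $g\in\mathbf{G}(F)$. For $\partial\in\mcD(F)$ put
$X_\partial:=g^{-1}\partial g\in F\otimes_\lfi\mfL$, so that
\begin{equation}\label{equ:Leibniz}
\partial(\Ad(g)z)=\Ad(g)\big(\partial z+[X_\partial,z]\big)
\qquad\text{for all }z\in F\otimes_\lfi\mfL.
\end{equation}
We define
\begin{gather*}
L:=\Ad(g^{-1})\mfL_O,\qquad\Lambda:=L\cap\mft,\qquad
\mcX:=L+\mft_O+\sum_{\partial\in\mcD(F)}OX_\partial,\\
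\delta:=[\mft_O:\Lambda],\qquad D:=[\mcX:L].
\end{gather*}
None of these changes if $g$ is multiplied on the left by an element of
$\mathbf{G}(O)$. In the rest of the paper
$$
w_\alpha:=\min\{v(\alpha(z))\mid z\in\Lambda\}.
$$

\begin{lem}\label{lem:X}
Let $\mathbf{B}\supseteq\mathbf{T}$ be any Borel subgroup, with Lie
algebra $\mfb=\mft\oplus\mfn$.
\begin{enumerate}
\item[(a)] One has $\Lambda\subseteq\Lambda_w\subseteq\mft_O$ and
$\mcX\subseteq L+\mfn$. Hence $D=[\mcX\cap\mfn:L\cap\mfn]$.
\item[(b)] Let $\mfn'\subseteq\mfn$ be the sum of the root spaces for a
set $\Psi$ of roots. Then $\mcX\cap\mfn'$ is a lattice in $\mfn'$, and
$$
[\mcX\cap\mfn':L\cap\mfn']\le\sum_{\alpha\in\Psi}w_\alpha+\delta
-[\mft_O:\Lambda_w].
$$
\item[(c)] One has $D\le\frac h2\,\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By the Iwasawa decomposition we may assume that $g\in\mathbf{B}(F)$.
Then $L\cap\mfb=\Ad(g^{-1})\mfb_O$ projects onto $\mft_O$ along $\mfn$.
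Thus $\Lambda\subseteq\mft_O\subseteq L+\mfn$, and
$\Lambda\subseteq\Lambda_w$ by the definition of $w$. The element
$X_\partial$ lies in $\mfb$. On its $\mft$-component a root $\alpha$
takes the value $\partial(\alpha(g))/\alpha(g)\in O$, where $\alpha$ is
regarded as a character of $\mathbf{B}$. Hence
$X_\partial\in\mft_O+\mfn\subseteq L+\mfn$.

(b) As the residue field is infinite, there is $z\in\Lambda$ with
$v(\alpha(z))=w_\alpha$ for all $\alpha$. We have $\Ad(g)z\in\mfL_O$,
so \eqref{equ:Leibniz} gives $\partial z+[X_\partial,z]\in L$. Moreover,
$\partial z\in\Lambda_w$. Together with $[L,z]\subseteq L$ and
$[\mft_O,z]=0$, this shows that $[\mcX,z]\subseteq L+\Lambda_w$.

Thus $\ad z$ maps $\mcX\cap\mfn'$ into $(L+\Lambda_w)\cap\mfn'$. The
quotient of this lattice by $L\cap\mfn'$ embeds into
$(L+\Lambda_w)/L\cong\Lambda_w/\Lambda$, which has length
$\delta-[\mft_O:\Lambda_w]$. Finally, the determinant of $\ad z$ on
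$\mfn'$ has valuation $\sum_{\alpha\in\Psi}w_\alpha$.

(c) By (a), (b) and Lemma~\ref{lem:roots},
$D\le\delta+(h/2-1)[\mft_O:\Lambda_w]\le h\delta/2$.
\end{proof}

\subsection{From lattices to the abscissa}
All of our remaining upper bounds are obtained from the next
proposition.

\begin{pro}\label{pro:main}
Let $\gamma$ be a real number such that $D\le\gamma\delta$ for all $F$
as above and all $g\in\mathbf{G}(F)$. Then
$$
\alpha(\mathsf{G}^m)\le a:=\max\Big\{\frac2h,\
\frac{2(\gamma-1)}{h+2}\Big\}.
$$
\end{pro}

\begin{proof}
By Proposition~\ref{pro:criterion} it suffices to show that
$H\le(a+2)\eta$ for every test point $(F,y,N)$. Replacing $F$ by a
finite extension of ramification index $e$, and $N$ by $eN$, produces a
test point. This multiplies $\eta$ by $e$, and $H$ by at least $e$. We
are therefore free to make such extensions.

Identify $\mfL_O^\vee$ with $\mfL_O$ by the Killing form. The $e_i$ are
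then the valuations of the elementary divisors of $\ad y$. By (T1) the
element $y$ is regular semisimple. So we may assume that
$F\supseteq\lfi'$ and that $y=\Ad(g)t$, with $g\in\mathbf{G}(F)$ and
$t\in\mft$. Put
$$
b_\alpha:=v(\alpha(t))\in\N_0,\qquad R:=\sum_{\alpha>0}(N-b_\alpha),
\qquad c:=[\Lambda_b:\varpi^N\mft_O].
$$
Let $\pr$ and $\pr'$ be the orthogonal projections onto $\mft$ and
$\mft^\perp$. As $L$ is self-dual, $\pr L$ is the dual lattice of
$\Lambda$ in $\mft$. Therefore
\begin{equation}\label{equ:dual}
\begin{split}
[\pr L:\mft_O]&=\delta,\\
[\pr'L:L\cap\mft^\perp]&=[L:\Lambda\oplus(L\cap\mft^\perp)]
=[\pr L:\Lambda]=2\delta.
\end{split}
\end{equation}
For $\partial\in\mcD(F)$ we have $\partial t\in\Lambda_b$. Thus
\eqref{equ:Leibniz} and (T3) yield
\begin{equation}\label{equ:sandwich}
\varpi^NL\subseteq\Ad(g^{-1})T(y)\subseteq\Lambda_b\oplus[t,\pr'\mcX].
\end{equation}
We derive three inequalities.

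First, projecting \eqref{equ:sandwich} to $\mft$ gives $\varpi^N\pr
L\subseteq\Lambda_b$, so $\delta\le c$ by \eqref{equ:dual}.
Lemma~\ref{lem:roots} shows that $c=rN-[\mft_O:\Lambda_b]\le
rN-\frac2h\sum_{\alpha>0}b_\alpha$. Hence
\begin{equation}\label{equ:first}
0\le\delta\le c\le2R/h.
\end{equation}

Secondly, the lattices $L$ and $\Lambda\oplus\pr'L$ have relative index
$0$. The determinant of $\ad t$ on $\mft^\perp$ has valuation
$2\sum_{\alpha>0}b_\alpha$. Moreover,
$[\pr'\mcX:\pr'L]=D-[\mcX\cap\mft:\Lambda]\le D-\delta$, because
$\mft_O\subseteq\mcX$. So \eqref{equ:sandwich} gives
\begin{equation}\label{equ:second}
\begin{split}
H&\le[\Lambda_b:\varpi^N\Lambda]+\big[[t,\pr'\mcX]:\varpi^N\pr'L\big]\\
&\le(c+\delta)+(2R+D-\delta)=2R+c+D.
\end{split}
\end{equation}

Thirdly, exactly $2\kappa$ of the $e_i$ are finite. Their sum is the
index of $[t,L]=[t,\pr'L]$ in $L\cap\mft^\perp$, which equals
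$2\sum_{\alpha>0}b_\alpha-2\delta$ by \eqref{equ:dual}. Hence
\begin{equation}\label{equ:third}
\eta\ge\frac12\sum_{e_i<\infty}(N-e_i)=R+\delta.
\end{equation}

From \eqref{equ:second} and \eqref{equ:third} we obtain $H-2\eta\le
c+(\gamma-2)\delta$. The inequality
$$
c+(\gamma-2)\delta\le a\,(hc/2+\delta)
$$
is linear in $\delta$. By the choice of $a$ it holds for $\delta=0$ and
for $\delta=c$, and hence for $0\le\delta\le c$. By \eqref{equ:first}
and \eqref{equ:third}, its right-hand side is at most $a\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}(a)]
By Lemma~\ref{lem:X}(c) we may take $\gamma=h/2$ in
Proposition~\ref{pro:main}, and this gives the upper bound. The lower
bound is that of \eqref{equ:AKOV}, with $\rho=\kappa$ and $d-2\rho=r$.
The two bounds agree for $h\le4$.
\end{proof}

\section{Groups of type $A_{n-1}$}\label{sec:typeA}

\subsection{Upper bounds}
In type $A$ we can roughly halve the constant in Lemma~\ref{lem:X}(c).
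We use Lemma~\ref{lem:X}(b) only for roots of large height. The other
roots are controlled by comparing different Borel subgroups.

\begin{pro}\label{pro:typeA}
Let $\Phi=A_{n-1}$ with $n\ge2$. Then $D\le\frac{n+6}{4}\,\delta$. For
$n\in\{5,6,7\}$ one has $D\le(2+\frac2n)\,\delta$.
\end{pro}

\begin{proof}
Let $\mathbf{T}$ be the diagonal torus of $\PGL_n$, lift $g$ to
$\GL_n(F)$, and put $M:=g^{-1}O^n$. Then $L$ consists of the traceless
matrices that preserve $M$. The diagonal matrices preserving $M$ form
the ring $A=O\cdot1\oplus\Lambda$, which has index $\delta$ in $O^n$.

\smallskip

\noindent\emph{Step 1: averages.} For $S\subseteq\{1,\dots,n\}$ let
$F^S$ be the corresponding coordinate subspace. For $i\in S$ put
\begin{align*}
\nu(i,S)&:=\min\{v(z_i)\mid z\in M\cap F^S\},\\
\ell(i,S)&:=\min\{v(f_i)\mid f\in A,\ f_j=0\text{ for all }
j\in S\setminus\{i\}\}.
\end{align*}
Let $\nu_k$ be the average of $\nu(i,S)$ over all pairs $i\in S$ with
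$|S|=k$. Let $\Delta_k$ be the average of $\ell(i,S)$ over all pairs
$i\in S$ with $|S|=k+1$.

The number $\ell(i,S)$ increases with $S$. As $1\in A$, we have
$\ell(i,\{i\})=0$ and $\ell(i,\{i,j\})=w_{ij}$, where $w_{ij}$ is the
value of $w$ on the root indexed by $(i,j)$. A triangular basis of $A$
shows that $\delta=\sum_k\ell(k,\{1,\dots,k\})$, and the same holds for
every ordering of the coordinates. Averaging, we find that $\Delta_1$ is
the average of $w$ over $\Phi$, and that
\begin{equation}\label{equ:Delta}
0\le\Delta_1\le\dots\le\Delta_{n-1},\qquad
\Delta_1+\dots+\Delta_{n-1}=\delta.
\end{equation}
Let $i\in S\subseteq S'$. An element of $A$ that vanishes on
$S'\setminus S$ maps $M\cap F^{S'}$ into $M\cap F^S$. Hence
$$
\nu(i,S)-\nu(i,S')\le\ell\big(i,(S'\setminus S)\cup\{i\}\big),
$$
and averaging gives $\nu_j-\nu_{j+k}\le\Delta_k$. For $1\le k\le n-1$ it
follows that
\begin{equation}\label{equ:telescope}
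\sum_{i=1}^{n-k}(\nu_i-\nu_{i+k})=\sum_{i=1}^{k}(\nu_i-\nu_{i+n-k})
\le k\Delta_{n-k}.
\end{equation}

\smallskip

\noindent\emph{Step 2: a single ordering.} Write $[j]:=\{1,\dots,j\}$
and $\mu_j:=\nu(j,[j])$. Let $\mfn_k$ be the space of matrices whose
$(i,j)$-entry vanishes whenever $j-i<k$, so that $\mfn=\mfn_1$. The
lattice $M$ is the image of $\bigoplus_j\varpi^{\mu_j}O$ under an upper
unitriangular matrix. Conjugation by such a matrix is trivial on
$\mfn_k/\mfn_{k+1}$. So the image of $L\cap\mfn_k$ in this quotient is
given by the conditions $v(X_{ij})\ge\mu_i-\mu_j$, where $j-i=k$.

We claim that every $X\in\mcX\cap\mfn_k$ satisfies
\begin{equation}\label{equ:entry}
v(X_{ij})\ge\nu(i,[j])-\mu_j\qquad\text{for }j-i=k.
\end{equation}
Consider the Borel subgroup for the ordering in which $i$ has been moved
to the place directly after $j$. By Lemma~\ref{lem:X}(a) there is an
element $X'$ of its nilradical with $X-X'\in L$. Now $X'$ maps $F^{[j]}$
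into $F^{[j]\setminus\{i\}}$, and $X$ preserves $F^{[j]}$. Hence $X-X'$
preserves $M\cap F^{[j]}$. Choose $z\in M\cap F^{[j]}$ with
$v(z_j)=\mu_j$. The $i$th coordinate of $(X-X')z$ is $X_{ij}z_j$, and it
has valuation at least $\nu(i,[j])$. This proves \eqref{equ:entry}.

Let $1\le l\le n-1$. We apply \eqref{equ:entry} to the quotients
$\mfn_k/\mfn_{k+1}$ with $k\le l$, and Lemma~\ref{lem:X}(b) to
$\mfn_{l+1}$. Lemma~\ref{lem:roots} gives
$[\mft_O:\Lambda_w]\ge(n-1)\Delta_1$, so we obtain
$$
D\le\sum_{1\le j-i\le l}\big(\nu(i,[i])-\nu(i,[j])\big)
+\sum_{j-i>l}w_{ij}+\delta-(n-1)\Delta_1.
$$

\smallskip

\noindent\emph{Step 3: all orderings.} The last inequality holds for
every ordering of the coordinates. Averaging over all of them and using
\eqref{equ:telescope}, we arrive at
\begin{equation}\label{equ:star}
D\le\sum_{k=1}^lk\Delta_{n-k}+\Big(\binom{n-l}{2}-n+1\Big)\Delta_1
+\delta.
\end{equation}
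Take $l=\lfloor n/2\rfloor$ and put $l':=n-1-l\le l$. By
\eqref{equ:Delta} and Chebyshev's sum inequality,
$$
\sum_{k=1}^lk\Delta_{n-k}\le\frac{l+1}{2}\sum_{k=l'+1}^{n-1}\Delta_k,
\qquad
\binom{n-l}{2}\Delta_1\le\frac{l'+1}{2}\sum_{k=1}^{l'}\Delta_k.
$$
Hence $D\le\frac{l+3}{2}\delta\le\frac{n+6}{4}\delta$.

For $n=5$ and $n=6$ we take $l=1$ in \eqref{equ:star} and find,
respectively,
$$
D\le\Delta_4+2\Delta_1+\delta\le2\delta,\qquad
D\le\Delta_5+5\Delta_1+\delta\le\tfrac{11}{5}\delta.
$$
For $n=7$ the choices $l=1$ and $l=2$ give
$$
D\le\Delta_6+9\Delta_1+\delta,\qquad
D\le\Delta_6+2\Delta_5+4\Delta_1+\delta.
$$
Combining these with weights $2/9$ and $7/9$ yields
$$
D-\delta\le\Delta_6+\tfrac{14}{9}\Delta_5+\tfrac{46}{9}\Delta_1
\le\tfrac{23}{18}(\Delta_6+\Delta_5+4\Delta_1)\le\tfrac{23}{18}\delta.
$$
As $2<\frac{12}{5}$, $\frac{11}{5}<\frac73$ and
$\frac{41}{18}<\frac{16}{7}$, the proof is complete.
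\end{proof}

\subsection{The abscissa of convergence}

\begin{proof}[Proof of Theorem~\ref{thm:typeA}]
Here $h=n$. With $\gamma=(n+6)/4$, Proposition~\ref{pro:main} gives
$\alpha(G)\le\max\{2/n,1/2\}$. With $\gamma=2+2/n$ it gives
$\alpha(G)\le2/n$. So the assertions about $G$ follow from
Proposition~\ref{pro:typeA} and Theorem~\ref{thm:simple}(a).

For the lower bound we use block matrices, in the spirit of
\cite[Section~8]{LaLu08}. Let $\mfg=\spl_n(\lri)$, so that $d=n^2-1$.
Each non-zero functional modulo $\mfp^N$ is $\pi^k$ times a primitive
functional modulo $\mfp^{N-k}$ of the same degree. Hence
\eqref{equ:zeta} implies, for real $s\geq 0$ and all $N$,
\begin{equation}\label{equ:partial}
q^{-dm}\zeta_{\mathsf{G}^m}(s)\ge\sum_{y\in(\lri/\mfp^N)^d}
\deg(y,N)^{-s-2}.
\end{equation}
We let a traceless matrix $y$ represent the functional
$X\mapsto\Tr(yX)$. Modulo $\mfp^N$, the fibres of this map have size
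bounded independently of $N$.

Put $n_1:=\lfloor n/2\rfloor$ and $n_2:=n-n_1$. Let $k\in\N$ and
$N:=3k$. Let $\mathcal{Y}$ be the set of traceless matrices modulo
$\mfp^{N}$ of the shape
$$
y=\begin{pmatrix}\pi^ky_{11}&y_{12}\\
\pi^{2k}y_{21}&\pi^ky_{22}\end{pmatrix},
$$
where the blocks $y_{ij}$ are integral of size $n_i\times n_j$, and
$y_{12}$ has rank $n_1$ modulo $\mfp$. Then $|\mathcal{Y}|\ge
Cq^{2kd}$, with $C>0$ independent of $k$.

Choose a basis of $\mfg$ adapted to the blocks. Give its upper right,
block diagonal and lower left members the weights $3k/2$, $k/2$ and
$-k/2$, respectively. For $y$ as above and basis elements $X,X'$, the
$\mfp$-adic valuation of $\Tr(y[X,X'])$ is at least the sum of the
weights of $X$ and $X'$. So a principal Pfaffian has valuation at least
the sum of the weights of its rows. The differences between $N/2$ and
the three weights are $0$, $k$ and $2k$. Their sum over the whole basis
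is $kd$, and therefore $\deg(y,N)\le q^{kd}$.

Modulo $\mfp^k$, the image of each $y\in\mathcal{Y}$ is the span of the
first $n_1$ standard basis vectors. Lower block unitriangular matrices
move this submodule to $q^{kn_1n_2}$ different positions. Conjugating
$\mathcal{Y}$ accordingly, we obtain as many disjoint sets, on all of
which $\deg(y,N)\le q^{kd}$. The right-hand side of \eqref{equ:partial}
is thus at least a positive constant times
$$
q^{kn_1n_2+2kd-(s+2)kd}=q^{k(n_1n_2-sd)}.
$$
This is unbounded in $k$ if $s<n_1n_2/d$. Hence
$\alpha(\SL_n(\lri))\ge\lfloor n^2/4\rfloor/(n^2-1)\ge1/4$. The bound
exceeds $2/n$ for $n\ge9$, and for $n=8$ it equals $16/63>2/8$.
\end{proof}

Aizenbud and Avni \cite{AiAv16} point out that it is unknown whether the
sequence $\alpha(\SL_n(\Z_p))$ converges. By Theorem~\ref{thm:typeA} all
its limit points lie in $[1/4,1/2]$. We know of no construction that
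improves on the one above.

\begin{qun*}
Is $\lim_{n\to\infty}\alpha(\SL_n(\Z_p))=1/4$?
\end{qun*}

\section{Orthogonal and symplectic groups}\label{sec:classical}

For the remaining classical types we apply Proposition~\ref{pro:typeA}
to a Levi subgroup.

\begin{proof}[Proof of Theorem~\ref{thm:simple}(b)]
Let $\mathbf{B}\supseteq\mathbf{T}$ be a Borel subgroup. Let
$\mathbf{P}\supseteq\mathbf{B}$ be the parabolic subgroup, of a fixed
type, whose Levi factor has root system $A_{r-1}$. Its nilradical $\mfu$
has dimension $\kappa-r(r-1)/2$. We may assume that
$g\in\mathbf{B}(F)$. Let $g_1$ be the image of $g$ under
$\mathbf{P}\to\PGL_r$, and mark the objects attached to $g_1$ with the
index $1$.

The induced map $\mfb\to\mfb_1$ sends $\mft_O$, $L\cap\mfb$ and
$L\cap\mfn$ onto $\mft_{1,O}$, $L_1\cap\mfb_1$ and $L_1\cap\mfn_1$,
respectively. It sends $X_\partial$ to $g_1^{-1}\partial g_1$. As
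$\mcX\cap\mfb$ is generated by $L\cap\mfb$, $\mft_O$ and the
$X_\partial$, it follows that $\mcX\cap\mfn$ is mapped into
$\mcX_1\cap\mfn_1$. Also $\Lambda$ is mapped into $\Lambda_1$, so that
$\delta_1\le\delta$. The kernel of $\mfn\to\mfn_1$ is $\mfu$. By
Proposition~\ref{pro:typeA} and Lemma~\ref{lem:X},
$$
D\le D_1+[\mcX\cap\mfu:L\cap\mfu]
\le\frac{r+6}{4}\,\delta+\sum_{\alpha\text{ a root of }\mfu}w_\alpha
+\delta.
$$
Now average over the Weyl group conjugates of $\mathbf{B}$. By
Lemma~\ref{lem:roots}, the average of the sum is at most
$\delta\dim\mfu/r$. Since $r\ge h/2$, we obtain
$$
D\le\Big(\frac{r+6}{4}+\frac h2-\frac{r-1}{2}+1\Big)\delta
=\Big(\frac h2-\frac r4+3\Big)\delta\le\Big(\frac{3h}{8}+3\Big)\delta.
$$
The claim follows from Proposition~\ref{pro:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
The group $G$ has an open subgroup which is a direct product of groups
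with simple Lie algebras. The zeta function of this subgroup is the
product of those of the factors, so $\alpha(G)$ is the largest of their
abscissae. By Theorem~\ref{thm:simple}(a), a factor of type $A_1$ has
abscissa $1$, and a factor with $3\le h\le30$ has abscissa at most
$7/8$. A factor with $h>30$ is of classical type. Its abscissa is less
than $7/8$ by Theorems~\ref{thm:simple}(b) and~\ref{thm:typeA}.
\end{proof}

\end{document}
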